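# Siegel units and isogeny estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field and $E/K$ an elliptic curve without complex multiplication, of height $h$. We prove that every cyclic $K$-isogeny from $E$ has degree $\ll_{K,\varepsilon}h^{1+\varepsilon}$. The best exponent known before was $2$. We also bound the modulus of a congruence between two elliptic curves linearly in their heights. Both results are unconditional. The proofs use two determinants, one made of Siegel units and the other of products of Eisenstein series.

## 1. Notations and Introduction

### 1.1. Notations

**1.1.1. Heights.** For a place $v$ of a number field $L$, the absolute value $|\cdot|_v$ extends one of the usual absolute values of $\mathbf Q$, and $n_v=[L_v:\mathbf Q_v]/[L:\mathbf Q]$. For an elliptic curve $E$ over $\overline{\mathbf Q}$ put
$$h(E)=\max\Big(1,\sum_v n_v\log^+|j(E)|_v\Big).$$
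By the comparison with the Faltings height [F], an isogeny $E\to E_1$ of degree $n$ gives
$$h(E_1)\ll h(E)+\log n. \tag{1}$$
We write $\omega(N)$ for the number of prime factors of $N$, and $\chi$ for the cyclotomic character.

**1.1.2. Primes.** A prime $\mathfrak q$ of $K$ has *degree one* if $K_{\mathfrak q}=\mathbf Q_\ell$. The letter $\ell$ always denotes the residue characteristic of $\mathfrak q$.

A degree one prime with $\ell\ge5$ is *good* for $E$ if some curve over $\mathbf Q_\ell$ with invariant $j(E)$ has good reduction. If $j(E)\ne0,1728$, that curve is a quadratic twist of $E$. The prime is *regular* for $E$ if $j(E)$ and $j(E)-1728$ are units at $\mathfrak q$. Regular primes are good.

If $j(E)\neq 0,1728$, the sum of $\log\ell$ over the non-regular primes of degree one is $\ll_K h(E)$. If $j(E)\in\{0,1728\}$, every degree one prime with $\ell\geq 5$ is good.

**1.1.3. Modular forms.** Put $q=e^{2i\pi\tau}$ and $q_z=e^{2i\pi z}$. Let $c_4,c_6$ be the level one Eisenstein series of weights $4,6$ with constant term $1$, and let $\Delta=q\prod(1-q^n)^{24}$. As in [W, §2], we write $E^{(1)}_{\alpha,\beta}$ for the Eisenstein series of weight one, and
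$$\theta(\tau,z)=q^{1/12}(q_z^{1/2}-q_z^{-1/2})\prod_{n\ge1}(1-q^nq_z)(1-q^nq_z^{-1}).$$

### 1.2. Introduction

**1.2.1. Exceptional primes.** Kato's Euler system is built from Siegel units, and its reciprocity law relates it to products of Eisenstein series ([Ka], [W]). The standard Euler system arguments give sharp bounds on Selmer groups at the primes where the Galois representation has large image. Over a general number field, the unconditional control of the other primes in terms of the height comes from isogeny estimates. We apply the same two families of modular forms to these estimates.

Let $E/K$ be without complex multiplication, with a cyclic $K$-isogeny of degree $N$. Masser and Wüstholz [MW] proved $N\ll h(E)^4$. Pellarin [P] lowered the exponent to $2$, and Gaudron and Rémond [GR] gave a version with small explicit constants.

One expects $N$ to be bounded in terms of $K$. Mazur [Ma] proved this for $K=\mathbf Q$. Larson and Vaintrob [LV1], following Momose [Mo], bounded the prime factors of $N$ under the Generalized Riemann Hypothesis, when $K$ contains no Hilbert class field of an imaginary quadratic field.

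**1.2.2. The results.**

**Theorem 1.1.** *Let $K$ be a number field and $\varepsilon>0$. If $E/K$ has no complex multiplication and has a cyclic $K$-isogeny of degree $N$, then*
$$N\ll_{K,\varepsilon}h(E)^{1+\varepsilon}.$$

**Corollary 1.2.** *If $E/K$ has no complex multiplication and $p>c(K,\varepsilon)\,h(E)^{1+\varepsilon}$, then $\mathrm{Gal}(\overline K/K)\to\mathrm{GL}(T_pE)$ is surjective.*

Under the Generalized Riemann Hypothesis, a bound linear in the logarithm of the conductor is known [LV2].

**Theorem 1.3.** *Let $E,E'$ be elliptic curves over $K$ that are not isogenous over $\overline K$, with $E$ without complex multiplication. If $E[N]\simeq E'[N]$ as Galois modules, then*
$$N\ll_K h(E)+h(E').$$

These statements fall short of the conjectured bounds independent of the curves. Unlike those of [MW], [P] and [GR], the constants depend on $K$ and not only on its degree. They are effective in Corollary 1.2, in Theorem 1.3, and in Theorem 1.1 for squarefree $N$. For general $N$ we use Faltings' theorem to dispose of the powers of finitely many primes.

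**1.2.3. Overview of the method.** The proof of Theorem 1.1 has three steps.

- The classification of isogeny characters in [LV1] leaves two cases. In the first, $E$ is supersingular at most degree one primes of norm about $N^{2-\varepsilon}$. In the second, its Frobenius lies in a fixed imaginary quadratic field at most degree one primes of norm about $N^{1-\varepsilon}$ (§4).
- In the first case, $E$ and the isogenous curve are linked by a small isogeny modulo each of these primes. This makes certain determinants of Siegel units highly divisible (§3.2).
- In the second case, the point of $X_0(N)$ is congruent modulo each of these primes to a CM point of small conductor. This makes a determinant of products of Eisenstein series highly divisible (§3.3).

The product formula then bounds $h(E)$ from below.

Several ideas are borrowed. Comparing isogenies modulo many primes with a height goes back to the Chudnovskys [CC] and Graftieaux [G], and appears in the setting of Hecke correspondences in Charles [Ch]. Our first determinant is a minor of Loewner's matrix [Lo], used as an interpolation determinant in the manner of Laurent. The second is a confluent Vandermonde determinant as in Cantor and Straus [CS]; it stands in for the arithmetic Hodge index theorem.

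## 2. Siegel units and Eisenstein series

In §§2–3 the implied constants are absolute.

### 2.1. Values of modular functions

**Lemma 2.1.** *Let $f$ be a modular function for $\Gamma(n)$, holomorphic on the upper half plane, and let $\kappa\geq0$. Suppose that $f\circ\gamma\in q^{-\kappa}\overline{\mathbf Z}[[q^{1/n}]]$ for every $\gamma\in\mathrm{SL}_2(\mathbf Z)$. Then $f$ is integral over $\overline{\mathbf Z}[j]$. At a point where $j$ is algebraic, $|f|_v\le\max(1,|j|_v)^\kappa$ for every finite place $v$.*

*Proof.* The $r$-th elementary symmetric function of the $f\circ\gamma$, for $\gamma\in\mathrm{SL}_2(\mathbf Z/n)$, is a polynomial in $j$ of degree at most $r\kappa$. Its $q$-expansion is integral, so its coefficients lie in $\overline{\mathbf Z}$. ∎

### 2.2. Siegel units

Let $E$ be an elliptic curve over $\overline{\mathbf Q}$, with a model $y^2=4x^3-g_2x-g_3$. Put $\xi=x/(g_2^3-27g_3^2)^{1/6}$. Up to a sixth root of unity, $\xi$ does not depend on the model.

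**Lemma 2.2.** *Let $n\ge3$, and let $P,Q\in E[n]$ with $P,Q,P\pm Q$ non-zero. Put $u=\xi(P)-\xi(Q)$. Then*
$$\big|\log|u|_v\big|\le\tfrac12\log^+|j(E)|_v+\begin{cases}-4\log|n|_v& v\text{ finite},\\ O(\log n)& v\text{ infinite}.\end{cases}$$

*Proof.* For $(a,b)\in(\frac1n\mathbf Z)^2\smallsetminus\mathbf Z^2$, let $g_{a,b}=q^{a^2/2}\theta(\tau,a\tau+b)$ be the Siegel unit. Up to roots of unity, it depends only on $(a,b)$ modulo $\mathbf Z^2$, and $\mathrm{SL}_2(\mathbf Z)$ permutes these units [KL]. For $0\le a<1$ and $z=a\tau+b$, it is a root of unity times
$$q^{B_2(a)/2}(1-q_z)\prod_{m\ge1}(1-q^mq_z)(1-q^mq_z^{-1}),\qquad |B_2(a)/2|\le\tfrac1{12}. \tag{2}$$
The classical factorization of $\wp(z_1)-\wp(z_2)$ gives, up to a root of unity,
$$u=\frac{g_{P+Q}\,g_{P-Q}}{g_P^2\,g_Q^2}.$$

After the power of $q$, every factor of (2) is a unit of $\overline{\mathbf Z}[[q^{1/n}]]$, except for $1-q_z$ when $a=0$. That factor divides $n$. Hence Lemma 2.1 applies to $(n^4u)^6$ and $(n^2/u)^6$ with $\kappa=3$. This settles the finite places.

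At an infinite place, uniformize the corresponding conjugate of $E$ with $\tau$ in the standard fundamental domain. The factors $1-q_z$ and $1-qq_z^{-1}$ have modulus between $c/n$ and $2$. The product of the remaining factors is bounded above and below. Finally $\log|q^{-1}|=\log^+|j|+O(1)$. ∎

### 2.3. Products of Eisenstein series

Let $N\ge3$. On the functions on $Y_0(N)$ consider the derivation
$$\partial=N\,\frac{c_4c_6}{\Delta}\;q\frac{d}{dq},\qquad\text{so that}\qquad \partial j=-N\,j(j-1728).$$

**Lemma 2.3.** *The space $\Delta^{-1}M_{12}(\Gamma_0(N))$ is spanned by a set $\mathcal F$ of functions integral over $\overline{\mathbf Z}[j]$ with the following property. For $f\in\mathcal F$, $0\le i\le N$ and $z\in Y_0(N)(\overline{\mathbf Q})$,*
$$\log|\partial^if(z)|_v\le(i+1)\log^+|j(z)|_v+\begin{cases}0& v\text{ finite},\\ O((i+1)\log N)& v\text{ infinite}.\end{cases}$$

*Proof.* Khuri-Makdisi [KM] proved that, for $N\geq3$, every modular form of weight at least $2$ on $\Gamma(N)$ is a polynomial in the weight one Eisenstein series $E^{(1)}_{\alpha,\beta}$ with $N\alpha=N\beta=0$. So we may take for $\mathcal F$ the traces from $\Gamma(N)$ to $\Gamma_0(N)$ of the functions
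$$\Delta^{-1}\prod_{r=1}^{12}2N\,E^{(1)}_{\alpha_r,\beta_r}.$$

The series $E^{(1)}_{\alpha,\beta}$ are permuted by $\mathrm{SL}_2(\mathbf Z)$ and by the Galois action on coefficients. Their $q$-expansions [W, §2.1] show that $2NE^{(1)}_{\alpha,\beta}$ has integral coefficients and is $O(N^3)$ for $\operatorname{Im}\tau\ge\frac12$.

The operator $\partial$ preserves the integrality of series in $q^{1/N}$ and raises the order of the pole in $q$ by at most one. So Lemma 2.1 gives the bound at finite places.

The set $\mathcal F$ is Galois stable, so it remains to treat one complex embedding. Let $\tau$ lie in the fundamental domain, and let $\gamma\in\mathrm{SL}_2(\mathbf Z)$. On the disc of radius $\frac14$ about $\tau$ we have
$$f\circ\gamma\ll N^{O(1)}\max(1,|j(\tau)|),\qquad c_4c_6/\Delta\ll\max(1,|j(\tau)|).$$
Apply Cauchy's inequality $i$ times, shrinking the radius by $1/4i$ each time. ∎

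## 3. Two determinants

### 3.1. Loewner matrices

Let $A,B$ be disjoint sets with $m$ elements each. For $a\in A\cup B$ let $x_a,y_a$ be elements of a field, the $x_a$ being distinct. The *Loewner matrix* is
$$\Lambda=\Big(\frac{y_a-y_b}{x_a-x_b}\Big)_{a\in A,\ b\in B}.$$

**Lemma 3.1.** *(1) If $y_a=\varphi(x_a)$ for all $a\in A\cup B$, with $\varphi$ a rational function of degree at most $r$, then $\operatorname{rank}\Lambda\le r$.*

*(2) If $\operatorname{rank}\Lambda\le r<m$, there is a rational function $\varphi$ of degree at most $r$ such that $y_a=\varphi(x_a)$ for at least $m-r$ elements $a\in A$.*

*Proof.* (1) Write $\varphi=U/V$ in lowest terms. The polynomial $(U(s)V(t)-U(t)V(s))/(s-t)$ has degree less than $r$ in each variable. Its values at the $(x_a,x_b)$ give $\Lambda$, after scaling rows and columns.

(2) Choose a non-trivial relation $\sum_b c_b\Lambda_{a,b}=0$ among $r+1$ columns. With $b,b'$ running over these columns, put
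$$V(s)=\sum_bc_b\prod_{b'\ne b}(s-x_{b'}),\qquad U(s)=\sum_bc_by_b\prod_{b'\ne b}(s-x_{b'}).$$
Then $V\neq0$, and $y_aV(x_a)=U(x_a)$ for all $a\in A$. The polynomial $V$ vanishes at no more than $r$ of the $x_a$. ∎

Now let $E,E'$ be elliptic curves over $\overline{\mathbf Q}$, with coordinates $\xi,\xi'$ as in §2.2. Let $H\subset E$ be a subgroup of order $n\ge2000$, and let $\iota:H\to E'$ be an injective homomorphism. Choose disjoint subsets $A,B$ of $(H\smallsetminus H[2])/\pm1$, each with $m=\lfloor(n-4)/4\rfloor$ elements. Let $\Lambda_\iota$ be the Loewner matrix with $x_a=\xi(a)$ and $y_a=\xi'(\iota a)$. Its entries are monomials in Siegel units.

**Lemma 3.2.** *If $\operatorname{rank}\Lambda_\iota\le n/1000$, there is an isogeny $E\to E'$ of degree at most $n/1000$.*

*Proof.* Put $r=\lfloor n/1000\rfloor$, so that $m-r\ge n/5$. Take $\varphi$ from Lemma 3.1(2), of degree $\rho\le r$. It is not constant, because the $y_a$ are distinct.

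Let $\Gamma\subset E\times E'$ be the divisor $\xi'=\varphi\circ\xi$. It is finite of degree $2$ over $E$ and finite of degree $2\rho$ over $E'$, and $\Gamma^2=8\rho$. Let $G$ be the graph of $\iota$. Then $\Gamma$ contains at least $2(m-r)$ points of $G$, and it has at most two components. So some component $\Gamma_0$ contains a set $\Sigma\subset G$ with $|\Sigma|\ge n/5$. Curves on an abelian surface are nef, so $0\le\Gamma_0^2\le8r$.

Let $G_0$ be the stabilizer of $\Gamma_0$ in $G$. For $t\in G\smallsetminus G_0$ we have $|\Sigma\cap(\Sigma+t)|\le 8r$. Since $\sum_{t\in G}|\Sigma\cap(\Sigma+t)|=|\Sigma|^2$, we get
$$|G_0|\ge|\Sigma|-\frac{8rn}{|\Sigma|}\ge\frac{4n}{25}>8r.$$
The curve $\Gamma_0$ is pulled back from $(E\times E')/G_0$, so $|G_0|$ divides $\Gamma_0^2$. Therefore $\Gamma_0^2=0$, and $\Gamma_0$ is a translate of an elliptic curve.

Suppose that $\Gamma_0$ has degree $2$ over $E$. Then $\Gamma_0=\Gamma$ is stable under $(P,P')\mapsto(P,-P')$. It is therefore a translate of $E\times0$ or of $0\times E'$, which contradicts the finiteness of the two projections. So $\Gamma_0$ is the graph of a morphism $\alpha$ with $\xi'\circ\alpha=\varphi\circ\xi$. This morphism has degree $\rho$, and a translate of it is an isogeny. ∎

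### 3.2. A determinant of Siegel units

**Proposition 3.3.** *Let $E,E'$ be elliptic curves over $K$. Let $H\subset E(\overline K)$ be a subgroup of order $n$, and let $\mathcal I$ be a set of homomorphisms $H\to E'(\overline K)$. Assume that there is no $\overline K$-isogeny $E\to E'$ of degree at most $n/1000$.*

*Let $\mathcal Q$ be a set of degree one primes, prime to $n$ and good for $E$ and $E'$. Assume that at every place of $\overline K$ above $\mathcal Q$ there is an isogeny from the reduction of $E$ to that of $E'$, of degree at most $n/2000$, which agrees on $H$ with an element of $\mathcal I$. Then*
$$\sum_{\mathfrak q\in\mathcal Q}\log\ell\ \ll\ [K:\mathbf Q]\;|\mathcal I|\;\big(h(E)+h(E')+\log n\big).$$

*Proof.* Work in a number field $L$ over which all the objects below are defined. For $\iota\in\mathcal I$, let $\mathcal V_\iota$ be the set of places of $L$ above $\mathcal Q$ at which such an isogeny agrees with $\iota$. We have $\sum_{v|\mathfrak q}n_v=1/[K:\mathbf Q]$. So it suffices to prove, for each $\iota$,
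$$\sum_{v\in\mathcal V_\iota}n_v\log\ell\ll h(E)+h(E')+\log n. \tag{3}$$

Put $H_0=\ker\iota$. Replace $E$, $H$, $n$ by $E/H_0$, $H/H_0$, $n/|H_0|$. The two conditions on degrees are preserved, and (1) controls the new height. So we may assume that $\iota$ is injective. If $\mathcal V_\iota$ is not empty, then $n\ge2000$.

By Lemma 3.2, the matrix $\Lambda_\iota$ has a non-zero minor $D$ of size $s>n/1000$. Lemma 2.2 bounds its entries at every place, and gives
$$\sum_vn_v\log^+|D|_v\ll s\,\big(h(E)+h(E')+\log n\big). \tag{4}$$

Let $v\in\mathcal V_\iota$. Both curves have models with good reduction over $\mathbf Z_\ell^{\rm ur}$, and $\ell\nmid6n$. Hence the $\xi(a)$ and $\xi'(\iota a)$ lie in $\mathbf Z_\ell^{\rm ur}$, and the $\xi(a)$ are distinct modulo $\ell$.

The isogeny between the reductions induces on these coordinates a rational function of degree at most $n/2000<s/2$. By Lemma 3.1(1), $\Lambda_\iota$ has rank less than $s/2$ modulo $\ell$. The Smith normal form gives $|D|_v\le\ell^{-s/2}$. Now (3) follows from (4) and the product formula. ∎

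### 3.3. A determinant of Eisenstein series

For a point $z$ of $Y_0(N)$, write $h(z)$ for the height of the underlying curve.

**Proposition 3.4.** *Let $N\geq 3$, and let $x\in Y_0(N)(K)$ with $j(x)\ne0,1728$. Let $S\subset Y_0(N)(\overline{\mathbf Q})$ be a finite set of points with integral $j$-invariants and heights at most $h_S$, with $x\notin S$. Let $\mu\ge1$ be an integer with $|S|+\mu\le N/2$.*

*Let $\mathcal Q$ be a set of degree one primes, regular for $x$, with $\ell\nmid N$ and $\ell>\mu$. Assume that at every place of $\overline K$ above $\mathcal Q$, some $z\in S$ with $j(z)\in\mathbf Z_\ell^{\rm ur}$ has the same reduction as $x$. Then*
$$\sum_{\mathfrak q\in\mathcal Q}\log\ell\ \ll\ [K:\mathbf Q]\Big(\mu\,\big(h(x)+\log N\big)+\frac{|S|}{\mu}\,\big(h_S+\log N\big)\Big).$$

*Proof.* The space $\Delta^{-1}M_{12}(\Gamma_0(N))$ is the space of sections of the polar divisor of $j$ on $X_0(N)$. This divisor has degree $\psi\ge N$, and the genus satisfies $2g-2\le\psi/6$. The function $j-j(x)$ is a local parameter at $x$. By Riemann–Roch, the linear forms
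$$f\mapsto\partial^if(x)\quad(0\le i<\mu),\qquad f\mapsto f(z)\quad(z\in S)$$
are independent on this space. Evaluating them on $|S|+\mu$ suitable elements of $\mathcal F$ gives a non-zero determinant $D$. By Lemma 2.3,
$$\sum_vn_v\log^+|D|_v\ll\mu^2\big(h(x)+\log N\big)+|S|\,\big(h_S+\log N\big). \tag{5}$$

Let $v$ lie above $\mathcal Q$. All entries of the matrix are integral at $v$. The curve $Y_0(N)$ is smooth over $\mathbf Z[1/6N]$, and étale over the $j$-line away from $0$ and $1728$. So on the residue disc of $x$, each $f\in\mathcal F$ is a power series $\sum c_i(f)t^i$ in $t=j-j(x)$ with integral coefficients.

On this disc, $\partial$ is a unit times $d/dt$. Since $\ell>\mu$, the rows $(\partial^if(x))_f$ with $i<\mu$ span the same module as the rows $(c_i(f))_f$ with $i<\mu$. For the point $z$ of the hypothesis, $|t(z)|_v\le\ell^{-1}$. The row $(f(z))_f$ therefore lies in this module modulo $\ell^\mu$, and $|D|_v\le\ell^{-\mu}$. Conclude by (5) and the product formula. ∎

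## 4. Frobenius at small primes

### 4.1. Isogenies over a prime field

Discriminants of lattices of isogenies are well understood (see Kani [Kn]). We prove the version that we need.

**Lemma 4.1.** *Let $A,A'$ be elliptic curves over $\mathbf F_\ell$ with the same trace of Frobenius.*

*(1) There is an $\mathbf F_\ell$-isogeny $A\to A'$ of degree at most $2\sqrt\ell$.*

*(2) Let $\ell\nmid N$, and let $g:A[N]\to A'[N]$ be an isomorphism commuting with Frobenius. There is an isogeny $A\to A'$ of degree at most $2N\sqrt\ell$ which agrees on $A[N]$ with an integer multiple of $g$.*

*Proof.* Let $a$ be the common trace, and let $M=\mathrm{Hom}_{\mathbf F_\ell}(A,A')$. For a prime $r$, let $T,T'$ be the Tate modules, or the Dieudonné modules if $r=\ell$. They are free of rank two over $\mathbf Z_r$, with linear Frobenius operators $\pi,\pi'$.

The determinant is a quadratic form on $W=\mathrm{Hom}(T,T')$, and its bilinear form $(\ ,\ )$ is unimodular. By Tate's theorem, $M\otimes\mathbf Z_r$ is the kernel of
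$$\vartheta(f)=\pi'f-f\pi.$$
This operator has rank two, and the product of its non-zero eigenvalues is $4\ell-a^2$.

We have $(\vartheta f,f)=a\det f-a\det f=0$. Let $u,w$ be a basis of $(\ker\vartheta)^\perp$. Then for some $e_r\in\mathbf Z_r$,
$$\vartheta(f)=e_r\big((f,u)\,w-(f,w)\,u\big). \tag{6}$$
Taking the determinant on the span of $u,w$ gives
$$4\ell-a^2=e_r^2\big((u,u)(w,w)-(u,w)^2\big).$$
A primitive sublattice of a unimodular lattice has the same discriminant as its orthogonal complement, up to a unit. Put $e=\prod_r r^{v_r(e_r)}$. Then the degree is a positive binary form on $M$, of discriminant $-(4\ell-a^2)/e^2$. A positive binary form of discriminant $-d$ takes a non-zero value at most $\sqrt d$. This proves (1).

For (2), put $e'=\gcd(e,N)$. The map $f\mapsto((f,u),(f,w))$ is onto $\mathbf Z_r^2$, with kernel $M\otimes\mathbf Z_r$. Since $\vartheta(g)\equiv0\pmod N$, formula (6) shows that $e'g$ lies in $M/NM$. It has order $N/e'$ there. So the elements of $M$ that reduce to a multiple of $e'g$ form a sublattice of index $Ne'$. Its discriminant is at most $4\ell N^2$ in absolute value. ∎

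### 4.2. The isogeny character

From now on the constants may depend on $K$. Let $E/K$ have a cyclic $K$-subgroup $C$ of order $N$, with character $\lambda:\mathrm{Gal}(\overline K/K)\to(\mathbf Z/N)^*$.

Consider the imaginary quadratic fields $F\subset K$ that are the CM field of some elliptic curve over $K$. For each of them, fix such a curve $E_F$ with endomorphism ring $\mathcal O_F$. If $\mathfrak q$ is a prime of good reduction for $E_F$, its Frobenius is a generator $\varpi_{\mathfrak q}$ of $N_{K/F}\mathfrak q$. The element $\varpi_{\mathfrak q}^{12}$ does not depend on the choice of $E_F$.

We use the following unconditional result.

**Theorem 4.2** ([LV1, Theorem 1])**.** *There is an effective $p_0(K)$ such that, for every prime $p>p_0(K)$ dividing $N$, one of the following holds.*

*(a) $\lambda^{12}\equiv\chi^6\pmod p$.*

*(b) For one of the fields $F$, the character $\lambda^{12}$ modulo $p$ is the twelfth power of one of the two characters of $E_F[p]\otimes\overline{\mathbf F}_p$.*

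**Proposition 4.3.** *After enlarging $p_0(K)$, suppose that all prime factors of $N$ exceed $p_0(K)$. Then one of the following holds.*

*(a) $N$ is squarefree, and $\lambda^{12}\equiv\chi^6\pmod N$.*

*(b) All primes dividing $N$ split in one of the fields $F$. Moreover there are a divisor $M\ge\sqrt N$ of $N$ and an ideal $\mathfrak M$ with $\mathcal O_F/\mathfrak M=\mathbf Z/M$, such that*
$$\lambda^{12}(\mathrm{Frob}_{\mathfrak q})\equiv\varpi_{\mathfrak q}^{12}\pmod{\mathfrak M}$$
*for all primes $\mathfrak q\nmid N$ of good reduction for $E_F$.*

*Proof.* **The type does not depend on $p$.** Fix a degree one prime $\mathfrak q_0$ above $\ell_0$ at which all the $E_F$ have good reduction, and a Frobenius element $\phi$ at $\mathfrak q_0$. The trace $t$ of $\phi^{12}$ on $T_pE$ is an integer independent of $p\neq\ell_0$, and $|t|\le2\ell_0^{12}$.

Modulo $p$, the integer $t$ is congruent to $2\ell_0^6$ in case (a), and to $\mathrm{Tr}\,\varpi_{\mathfrak q_0}^{12}$ in case (b). For large $p$ these congruences are equalities. The roots of $T^2-tT+\ell_0^{12}$ then generate $\mathbf Q$ in case (a) and $F$ in case (b). So the case, and the field $F$, are the same for all $p\mid N$.

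In case (b), $\varpi_{\mathfrak q_0}^{12}$ reduces to an element of $\mathbf F_p$. For large $p$ this forces $p$ to split in $F$.

**Prime powers, at $p$.** Suppose that $p^k\,\|\,N$ with $k\ge2$, and let $v\mid p$. We may assume that $p>13$ and that $p$ is unramified in $K$. The curve $E$ becomes semistable over an extension $L/K_v^{\rm ur}$ of degree $1,2,3,4$ or $6$.

The $p$-torsion of $E/C[p]$ has two stable lines. It is therefore defined over an extension of $L$ of absolute ramification index at most $6(p-1)$. If the reduction were supersingular, some point of order $p$ of the formal group would have valuation at most $v(p)/(p^2-1)$. This is impossible, so the reduction is ordinary or multiplicative.

It follows that for $\sigma,\sigma'$ in the inertia group of $L$,
$$(\lambda(\sigma)-\chi(\sigma))(\lambda(\sigma')-1)\equiv0\pmod{p^k}.$$
On this group $\chi$ is non-trivial modulo $p$, so $\lambda$ equals $1$ or $\chi$ there modulo $p^k$. Hence, on the inertia group at $v$, the character $\lambda^{12}$ equals $1$ or $\chi^{12}$ modulo $p^k$. This excludes case (a). So $N$ is squarefree in that case.

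**Prime powers, away from $p$.** In case (b), let $\psi$ be the character of $E_F[\mathfrak p^k]$, with $\mathfrak p\mid p$ chosen so that $\lambda^{12}\equiv\psi^{12}\pmod p$. On inertia above $p$, the character $\psi$ also equals $1$ or $\chi$. So $\lambda^{12}\psi^{-12}$ is unramified above $p$.

If $\sigma$ lies in an inertia group away from $p$, then $\sigma^{12}$ is unipotent on $T_pE$. Hence $(\lambda(\sigma)^{12}-1)^2\equiv0\pmod{p^k}$, while $\psi(\sigma)^{12}=1$.

Thus $\lambda^{12}\psi^{-12}$, taken modulo $p^{\lceil k/2\rceil}$, is an unramified character of $p$-power order. It is trivial once $p$ exceeds the class number of $K$. Take $\mathfrak M=\prod\mathfrak p^{\lceil k/2\rceil}$. ∎

### 4.3. Traces of Frobenius

Keep the hypothesis of Proposition 4.3, and assume that $E$ has no complex multiplication. Fix $0<\eta<1/100$. The constants may now depend on $\eta$, and $N$ is large.

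Let $\mathcal P(X)$ be the set of degree one primes with $X/2<\ell\le X$ and $\ell\nmid N$ that are regular for $E$. For $\mathfrak q\in\mathcal P(X)$, choose a quadratic twist of $E$ with good reduction $A_{\mathfrak q}$. Let $\pi_{\mathfrak q}$ be its Frobenius and $a_{\mathfrak q}$ the trace. The subgroup $C$ is stable under $\pi_{\mathfrak q}$. If $\lambda_{\mathfrak q}$ is the value of $\lambda$ at a Frobenius element, then
$$a_{\mathfrak q}\equiv\pm(\lambda_{\mathfrak q}+\ell\lambda_{\mathfrak q}^{-1})\pmod N. \tag{7}$$

**Lemma 4.4.** *In case (a), let $X=N^{2-2\eta}$. Then $a_{\mathfrak q}=0$ for all but $O(XN^{-\eta/2})$ primes of $\mathcal P(X)$.*

*Proof.* By (7), $a_{\mathfrak q}^2\equiv(\zeta+\zeta^{-1}+2)\,\ell\pmod N$, where $\zeta=\lambda_{\mathfrak q}^2/\ell$ satisfies $\zeta^6=1$. There are at most $6^{\omega(N)}\ll N^{\eta/2}$ such $\zeta$. Fix one.

Write $N=N_1N_2$ with $N_1=\gcd(\zeta+\zeta^{-1}+2,N)$. Since $N$ is squarefree, $N_1$ divides $a_{\mathfrak q}$, and $a_{\mathfrak q}$ determines $\ell$ modulo $N_2$. So the number of $\ell$ with $a_{\mathfrak q}\ne0$ is at most
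$$\frac{4\sqrt X}{N_1}\Big(\frac X{N_2}+1\Big)\ll XN^{-\eta}.$$
∎

**Lemma 4.5.** *In case (b), let $X=N^{1-5\eta}$. For all but $O(XN^{-\eta/2})$ primes of $\mathcal P(X)$, we have $\mathbf Q(\pi_{\mathfrak q})\simeq F$, and the index $\nu=[\mathcal O_F:\mathbf Z[\pi_{\mathfrak q}]]$ satisfies $\gcd(\nu,N)\le N^\eta$.*

*Proof.* By (7), the pair $(a_{\mathfrak q},\varpi_{\mathfrak q})$ lies in one of the lattices
$$\Lambda_\zeta=\{(a,\varpi)\in\mathbf Z\times\mathcal O_F:\ a\equiv\zeta\varpi+\zeta^{-1}\bar\varpi\pmod{\mathfrak M}\},\qquad\zeta^{12}=1\text{ in }\mathbf Z/M.$$
There are $O(N^{\eta/2})$ of these lattices, each of index $M$. The pair also lies in the box $|a|\le2\sqrt X$, $|\varpi|\le\sqrt X$.

Fix $\zeta$, and let $V$ be the rational span of the points of $\Lambda_\zeta$ in the box. We show that either $O(XN^{-\eta})$ values of $\varpi$ occur among these points, or all the corresponding Frobenius elements lie in $F$.

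If $\dim V=3$, the number of points is $\ll X^{3/2}/M\ll XN^{-\eta}$. If the projection of $V$ to $F$ has dimension at most one, then $O(\sqrt X)$ values of $\varpi$ occur.

Otherwise $V$ is the graph of a linear form $a=\mathrm{Tr}(\gamma\varpi)$, with $\gamma\in F$. Let $I$ be the index in $\mathcal O_F$ of the projection of $\Lambda_\zeta\cap V$. The number of points is $\ll X/I$. Since $|\mathrm{Tr}(\gamma\varpi)|\le 2\sqrt X$, it is also $\ll X/|\gamma|+\sqrt X$. So we may assume that $I\le N^\eta$ and $|\gamma|\le N^\eta$.

For every $\varpi\in\mathcal O_F$, the number $\mathrm{Tr}(I\gamma\varpi)$ is an integer congruent to $I(\zeta\varpi+\zeta^{-1}\bar\varpi)$ modulo $\mathfrak M$. The discriminant $d_F$ is prime to $M$. Hence $I\gamma\equiv I\zeta$ and $I\bar\gamma\equiv I\zeta^{-1}$ modulo $\mathfrak M$.

So the integer $d_FI^2(\gamma\bar\gamma-1)$ is divisible by $M\ge\sqrt N$. It is $O(N^{4\eta})$, and therefore it is zero. Thus $\gamma\varpi_{\mathfrak q}\in F$ has trace $a_{\mathfrak q}$ and norm $\ell$, and $\mathbf Q(\pi_{\mathfrak q})\simeq F$.

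Finally, for a given $e$, there are $O(X/e)$ elements $\pi\in\mathcal O_F\smallsetminus\mathbf Z$ of norm at most $X$ whose index is divisible by $e$. Sum over the divisors $e>N^\eta$ of $N$. ∎

**Lemma 4.6.** *In case (b), let $X=N^{1-5\eta}$. Let $S$ be the set of points $(A,C')\in Y_0(N)(\overline{\mathbf Q})$ such that $A$ has an endomorphism $\pi\in\mathcal O_F\smallsetminus\mathbf Z$ preserving $C'$, whose index $\nu$ satisfies $\nu\le2\sqrt X$ and $\gcd(\nu,N)\le N^\eta$. Then $|S|\ll XN^{4\eta}$, and the points of $S$ have height $\ll\log N$.*

*Proof.* The conductor $f$ of $\mathrm{End}(A)$ divides $\nu$. By the class number formula for orders, there are $O(X)$ possible curves $A$. Each of them has a cyclic isogeny $\alpha:A\to A_0$ of degree $f$, with $\mathrm{End}(A_0)=\mathcal O_F$. By (1), this gives the bound on heights.

Fix $A$ and $e=\gcd(\nu,N)$. Let $P$ generate $C'$, with $\pi P=cP$. For $p^k\,\|\,N$, write the $p$-component of $\alpha(P)$ as $(y_1,y_2)\in A_0[\mathfrak p^k]\oplus A_0[\bar{\mathfrak p}^k]$. The endomorphism $\pi$ acts on the two summands by $p$-adic integers $\pi_1,\pi_2$ with $v_p(\pi_1-\pi_2)=v_p(\nu)$, and $(\pi_i-c)y_i=0$. Hence $e$ kills $y_1$ or $y_2$.

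So $e\,\alpha(P)\in A_0[\mathfrak N]$, for one of $2^{\omega(N)}$ ideals $\mathfrak N$ of norm $N$. Since $\gcd(f,N)\le e$, this condition defines a subgroup of $A[N]$ of order at most $Ne^3$. That subgroup contains at most $Ne^3/\varphi(N)$ cyclic subgroups of order $N$. Sum over $\mathfrak N$ and over the divisors $e\le N^\eta$ of $N$. ∎

## 5. The isogeny estimates

### 5.1. Proof of Theorem 1.1

Let $p\le p_0(K)$. For large $m$ the curve $X_0(p^m)$ has genus at least two, so it has finitely many $K$-points [F]. For each non-CM $j$-invariant among them, the cyclic $K$-isogenies have bounded degree, by Serre's open image theorem [S]. This degree does not depend on the twist. So the power of $p$ dividing $N$ is bounded in terms of $K$.

Replacing $C$ by a subgroup, we may assume that Proposition 4.3 applies. We may also assume that $N$ is large. Take $X$ as in Lemma 4.4 or Lemma 4.5, according to the case. Let $\mathcal Q\subset\mathcal P(X)$ be the set of primes that satisfy the conclusion of that lemma. The prime ideal theorem and §1.1.2 give
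$$X\ll\sum_{\mathfrak q\in\mathcal Q}\log\ell+h(E)+\log N. \tag{8}$$

**Case (a).** Put $E'=E/C$ and $C'=E[N]/C$. As $E$ has no complex multiplication, every isogeny $E\to E'$ has degree at least $N$.

Let $\mathfrak q\in\mathcal Q$, and put $A=A_{\mathfrak q}$. The curve $A$ and the quadratic twist of $A/C$ both have trace zero. Lemma 4.1(1) gives an isogeny $\alpha:A\to A/C$ over $\overline{\mathbf F}_\ell$ that anticommutes with Frobenius and has degree at most $2\sqrt X\le N/2000$.

Frobenius acts on $C$ by some $c$ with $c^2=-\ell$. It acts on $C'$ by $\ell/c=-c$. Since $2c$ is invertible modulo $N$, the subgroup $C'$ is the whole $(-c)$-eigenspace in $(A/C)[N]$. Hence $\alpha(C)\subset C'$.

Apply Proposition 3.3 with $H=C$ and $\mathcal I=\mathrm{Hom}(C,C')$, which has $N$ elements. Together with (1) and (8), it gives
$$N^{2-2\eta}\ll N\big(h(E)+\log N\big).$$

**Case (b).** Let $x=(E,C)\in Y_0(N)(K)$, and take $S$ from Lemma 4.6. Then $x\notin S$.

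Let $\mathfrak q\in\mathcal Q$. The prime $\ell$ splits in $F$, so $A_{\mathfrak q}$ is ordinary. Its canonical lift is defined over $\mathbf Z_\ell$ and carries the endomorphism $\pi_{\mathfrak q}$. The subgroup $C$ lifts to a $\pi_{\mathfrak q}$-stable subgroup. So, at each place above $\mathfrak q$, we obtain a point $z\in S$ with $j(z)\in\mathbf Z_\ell$ and with the same reduction as $x$.

Put $\mu=\lfloor N^{5\eta}\rfloor$. Then $\mu<X/2$, and $|S|+\mu\le N/2$ because $|S|\ll N^{1-\eta}$. Proposition 3.4 and (8) give
$$X\ll N^{5\eta}\big(h(E)+\log N\big)+XN^{-\eta}\log N.$$
The last term is $o(X)$.

In both cases $N^{1-10\eta}\ll h(E)+\log N$. Since $\eta$ is arbitrarily small, the theorem follows. ∎

### 5.2. Proof of Corollary 1.2

Let $p$ be large in terms of $K$, and suppose that the representation on $T_pE$ is not surjective. By [S], its image modulo $p$ lies in a Borel subgroup or in the normalizer of a Cartan subgroup. In the first case Theorem 1.1 applies. In the second case, Le Fourn [LF, §5] proved that $p\ll_{[K:\mathbf Q]}h(E)$. ∎

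### 5.3. Proof of Theorem 1.3

We may assume that $N$ is large. Let $g:E[N]\to E'[N]$ be an isomorphism of Galois modules, and put $X=(N/4000)^2$. Let $\mathcal Q$ be the set of degree one primes with $\ell\le X$ and $\ell\nmid N$ that are good for both curves. Then
$$N^2\ll\sum_{\mathfrak q\in\mathcal Q}\log\ell+h(E)+h(E')+\log N.$$

For $\mathfrak q\in\mathcal Q$, twist both curves by the same quadratic character, chosen so that $E$ has good reduction. Then $E'$ has potentially good reduction, and $E'[N]$ is unramified. So $E'$ has good reduction too [ST].

The two traces of Frobenius are congruent modulo $N$ and differ by at most $4\sqrt X<N$. They are therefore equal. By Lemma 4.1(2), there is an isogeny between the reductions, of degree at most $2N\sqrt X=N^2/2000$, which agrees on the $N$-torsion with a multiple of $g$.

Apply Proposition 3.3 with $H=E[N]$, $n=N^2$ and $\mathcal I=\{cg:c\in\mathbf Z/N\}$. We obtain
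$$N^2\ll N\big(h(E)+h(E')+\log N\big),$$
and the theorem follows. ∎
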